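# Irreducible admissible unitary representations of the algebra $A_\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible unitary representations of $A_\infty$ in which a dense set of vectors is annihilated by almost all Chevalley generators. No highest weight is assumed. Each representation is labeled by countably many real parameters and finitely many Young diagrams, and is realized in a tensor product of a finite signature module, a conjugate one, and a representation of level zero. The same problem is solved for the group $U(\infty)\times U(\infty)$. This proves Olshanski's completeness conjecture for the pairs $(U(2\infty),U(\infty)\times U(\infty))$ and $(U(\infty)\times U(\infty),U(\infty))$.

## 1. INTRODUCTION

We determine all irreducible admissible unitary representations of the Lie algebra $A_\infty$. Our starting point is the paper of Palev and Stoilova [14], where the finite signature representations of $A_\infty$ [13] are deformed to representations of the quantum algebra $U_h(A_\infty)$ [5]. These modules have two features. They possess a highest weight, and each vector is annihilated by all but finitely many of the generators $e_i,f_i,h_i$. The second feature gives a meaning to the infinite sums in $A_\infty$. The motivation of Ref. [14], quantum statistics with infinitely many degrees of freedom, calls in addition for a Hilbert space of states. One would therefore like to know all irreducible unitary representations having the second feature on a dense subspace, with or without a highest weight. We answer this question for the nondeformed algebra, $h=0$.

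In Olshanski's terminology these are the admissible representations of the pair $(U(2\infty),U(\infty)\times U(\infty))$, taken with a level $c\in\mathbf Z$. For this and the other classical pairs of infinite rank he constructed a large family of irreducible representations from tensor products of Fock spaces, and conjectured that the construction gives all of them [12]. The spherical representations are known [1], [2], [9], [15], [16], and so are the semibounded ones [6]. Completeness was proved by Nessonov for several noncompact groups, among them $GL(\infty)$ [7], and by Okounkov for the infinite symmetric group [8]. To our knowledge it has remained open for the two pairs treated here. Weight multiplicities are in general infinite, so algebraic classifications such as Ref. [3] do not apply.

Let $X=(-\infty,\tfrac12)\cup\{+,-\}$, where $+$ and $-$ are two extra labels. We prove that the irreducible admissible representations of level $c$ are labeled by a number $\gamma\ge0$ and by functions $m,\lambda,\mu$ on $X$, subject to the following conditions.

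(a) $m(x)\in\mathbf Z_+$, $\;m(0)=0$, $\;\sum_{x<1/2}m(x)|x|<\infty$, and $m(+)-m(-)=c$.

(b) $\lambda(x),\mu(x)$ are Young diagrams, almost all empty, and
$$\lambda_1(x)+\mu_1(x)\le m(x)\quad\text{if } 0<x<\tfrac12\text{ or }x=\pm,$$
$$\ell(\lambda(x))+\ell(\mu(x))\le m(x)\quad\text{if }x<0 .$$
The diagrams at $x=0$ are arbitrary.

The finite signature modules are those for which only the label $+$ is present.

The Fock models below are Olshanski's [12]. The labeling by families of diagrams, and the idea of restricting them by positivity, come from the theory of the infinite symmetric group [8], [11]. The new steps are an analyticity estimate (Proposition 2) and a calculus which recovers a representation from its lowest tensor type (Propositions 3–5). In Section 2 we treat the group $U(\infty)\times U(\infty)$. In Section 3 the result is carried over to $A_\infty$.

We use the following notation:

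- $\mathbf Z_+$ – the non-negative integers; $\mathfrak S_k$ – the symmetric group;
- $\lambda_1,\ \ell(\lambda),\ |\lambda|,\ \lambda^t$ – the length of the first row, the number of rows, the size and the transpose of a diagram; $S_\lambda$ – the Schur functor;
- $V=\ell^2$, with basis $e_1,e_2,\dots$; $\bar V$ – the conjugate space, with basis $\bar e_i$;
- $V^{k,l}=V^{\otimes k}\otimes\bar V^{\otimes l}$ – the Hilbert tensor product;
- $E_{ij}=e_i\otimes\bar e_j$ – the matrix units; $\mathcal U$ – the enveloping algebra of $gl_\infty$.

## 2. REPRESENTATIONS OF THE GROUP $U(\infty)\times U(\infty)$

Let $U=\bigcup_N U(N)$ and $G=U\times U$. All representations are unitary, and continuous on the subgroups of finite rank. For a representation $T$ of $G$ in $H$ set $\pi(u)=T(u,1)$ and $\tau(u)=T(u,u)$. Then
$$\tau(g)\pi(u)\tau(g)^{-1}=\pi(gug^{-1}),\qquad T(u,g)=\pi(ug^{-1})\tau(g).\tag{1}$$
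Any two representations $\pi,\tau$ obeying the first relation define $T$ by the second.

**Definition 1.** *A representation of $U$ is tame if the vectors fixed by the stabilizer of $e_1,\dots,e_N$ for some $N$ are dense. $T$ is admissible if $\tau$ is tame.*

By the theorem of Kirillov and Olshanski [4], [10], every tame representation is a direct sum of the modules $S_\lambda(V)\otimes S_\mu(\bar V)$, which are irreducible and pairwise inequivalent. Let $\mathcal H_{k,l}$ be the space of bounded maps $\xi:V^{k,l}\to H$ intertwining $U$ with $\tau$.

A tensor product $v$ of basis vectors is called a *monomial*. It has $k$ *slots* of type $V$ and $l$ slots of type $\bar V$, and is *standard* if its indices are distinct. The vectors $\xi(v)$ span a dense subspace of $H$. For standard $v$ the product $\langle\xi,\eta\rangle=\langle\xi(v),\eta(v)\rangle$ does not depend on $v$. It makes $\mathcal H_{k,l}$ a Hilbert space, on which $\mathfrak S_k\times\mathfrak S_l$ acts by permuting the slots. For any monomial, $\|\xi(v)\|^2\le k!\,l!\,\|\xi\|^2$.

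Let $Q_i$ be the projection which annihilates $\xi(v)$ if $v$ contains the index $i$, and fixes it otherwise. It is the weak limit of $\tau$ of the transposition $(i,n)$ as $n\to\infty$. Hence the $Q_i$ commute with each other, and $Q_i$ commutes with $\pi(u)$ and $\tau(u)$ if $ue_i=e_i$. We say that $y$ *avoids* $i$ if $Q_iy=y$. An index is *new* if it does not occur in the expression under consideration.

**Definition 2.** *An admissible $T$ has the asymptotic character $\chi$ if*
$$\langle\pi(u)y,y'\rangle=\chi(u)\langle y,y'\rangle\tag{2}$$
*whenever $y,y'$ avoid all $i$ with $ue_i\ne e_i$.*

For real $x\ne0,1$ put
$$F_x(z)=\begin{cases}(1+x(z-1))^{-1},&x<0,\\ 1+x(z-1),&0<x\le\frac12,\\ F_{1-x}(z^{-1}),&x>\frac12.\end{cases}\tag{3}$$
We need the Edrei–Voiculescu theorem [2], [15] (see also [1], [16]). Let $F$ be continuous on the unit circle, with $F(1)=1$. Then $\det F(u)$ is positive definite on $U$ if and only if
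$$F(z)=z^n\,e^{\gamma^+(z-1)+\gamma^-(z^{-1}-1)}\prod_{x\ne0,1}F_x(z)^{m(x)},\tag{4}$$
where $n\in\mathbf Z$, $\gamma^\pm\ge0$, $m(x)\in\mathbf Z_+$ and $\sum m(x)|x(1-x)|<\infty$. The parameters are determined by $F$. Note that $F$ is holomorphic near the circle.

**Proposition 1.** *An irreducible admissible $T$ has an asymptotic character. Every asymptotic character is $\det F(u)$, with $F$ as in (4).*

*Proof.* Let $u^{(n)}$ be $u$ with all indices shifted by $n$. Let $y,y'$ avoid all but finitely many indices. Conjugating by permutations, we see that $\langle\pi(u^{(n)})y,y'\rangle$ is constant for large $n$, and equals $\langle\pi(u)y,y'\rangle$ if $y,y'$ avoid the indices moved by $u$. Thus $\pi(u^{(n)})$ has a weak limit. It commutes with $T(G)$, so it is a scalar $\chi(u)$. This gives (2).

By (1) and (2), $\chi$ is continuous, central and positive definite, and $\chi(uu')=\chi(u)\chi(u')$ if $u,u'$ move disjoint sets of indices. Hence $\chi(u)=\det F(u)$, and the theorem quoted above applies. $\square$

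In Propositions 2–5, $T$ is admissible and has an asymptotic character $\chi=\det F$. It need not be irreducible.

**Proposition 2.** *For every monomial $v$ and every $N$, the vector $\xi(v)$ is analytic for $\pi(U(N))$. For $Y\in\mathcal U$ the map $\xi\mapsto\pi(Y)\xi(v)$ is bounded on $\mathcal H_{k,l}$.*

*Proof.* Put $d=k+l$. We may take $N\ge2d+1$ and larger than the indices of $v$. For a signature $\Lambda$ of $U(N)$ let $\Pi_\Lambda$ be the isotypic projection of $\pi$, and let $M=\max|\Lambda_i|$. Set
$$p(\Lambda)=\sum_v\|\Pi_\Lambda\xi(v)\|^2,$$
summing over all monomials with indices at most $N$. By (1) the function $\sum_v\langle\pi(u)\xi(v),\xi(v)\rangle$ is central on $U(N)$. It is therefore the sum of the normalized characters with the coefficients $p(\Lambda)$. Restricting it to the torus we get, for each weight $w$ of $\Lambda$,
$$\frac{p(\Lambda)}{\dim\Lambda}\le\sum_v\|\Pi^w\xi(v)\|^2,\tag{5}$$
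where $\Pi^w$ is the weight projection of $\pi$.

We claim that some weight $w$ has $d+1$ coordinates of modulus at least $M/(2d+2)-1$. By symmetry assume $\Lambda_1=M$. If $\Lambda_{d+1}\le-M/(2d+2)$, take $w=\Lambda$. Otherwise $\Lambda_1+\dots+\Lambda_{d+1}\ge M/2$. Replace these coordinates by integers with the same sum, differing from each other by at most one. The result is a weight of $\Lambda$ with the required property.

For each $v$, one of these $d+1$ coordinates has an index $i$ absent from $v$. By (2), the distribution of $\pi(E_{ii})$ in the vector $\xi(v)$ is given by the Fourier coefficients of $F$, which decay exponentially. So the right side of (5) is at most $Ce^{-\delta M}\|\xi\|^2$, with $C,\delta>0$ independent of $\xi$ and $\Lambda$. Since $\dim\Lambda$ grows polynomially in $M$, the norms $\|\Pi_\Lambda\xi(v)\|/\|\xi\|$ decay exponentially, uniformly in $\xi$. Both assertions follow. $\square$

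Let $\mathcal D$ be the span of the vectors $\pi(Y)\xi(v)$. Such a vector avoids every index occurring neither in $Y$ nor in $v$.

**Proposition 3.** *Let $Y$ be a product of matrix units, $v$ a monomial, and $Q$ a product of projections $Q_i$. Suppose that each index of $Y\otimes v$ not belonging to $Q$ occurs in $Y\otimes v$ only once. Let $w$ be the standard monomial formed by the basis vectors carrying these indices. Then $Q\pi(Y)\xi(v)=\eta(w)$ for a unique intertwiner $\eta$.*

*Proof.* The vector $y=Q\pi(Y)\xi(v)$ avoids all indices outside $w$. Let $i$ be an index of $w$, let $n$ be new, and let $g$ be the rotation by $\varphi$ in the plane of $e_i,e_n$. The expression for $y$ is linear in the factor with index $i$. By (1),
$$\tau(g)y=y\cos\varphi+y'\sin\varphi,$$
where $y'\perp y$ because their $\tau$-weights differ.

On the other hand, write $y=\sum_jy_j$ according to the number $j$ of tensor factors with index $i$. Then $\langle\tau(g)y,y\rangle=\sum_j\|y_j\|^2\cos^j\varphi$. Hence $y=y_1$. The weight of $y$ decides whether the one factor is $e_i$ or $\bar e_i$. This holds for every $i$, and the vectors with this content are exactly the $\eta(w)$. $\square$

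Let $v$ be standard, let its slot $r$ carry the index $i$, and let $v'$ be obtained by writing a new index $n$ in this slot. Proposition 3 allows us to define operators $b_r$ on $\mathcal H_{k,l}$ by
$$\begin{aligned}Q_i\pi(E_{ni})\xi(v)&=((1-b_r)\xi)(v')&&\text{for a slot of type }V,\\ Q_i\pi(E_{in})\xi(v)&=-(b_r\xi)(v')&&\text{for a slot of type }\bar V.\end{aligned}\tag{6}$$
By permutation invariance they do not depend on the choice of indices. By Proposition 2 they are bounded.

Now let $n_1,\dots,n_R$ be distinct and new, and let $v'$ carry $n_R$ in the slot $r$. If $y\in\mathcal D$ avoids $i,n_1,\dots,n_{R-1}$, then for the two types of slots, respectively,
$$\begin{aligned}\langle\pi(E_{n_Rn_{R-1}}\cdots E_{n_1i})\xi(v),y\rangle&=\langle((1-b_r)^R\xi)(v'),y\rangle,\\ \langle\pi(E_{n_{R-1}n_R}\cdots E_{in_1})\xi(v),y\rangle&=\langle((-b_r)^R\xi)(v'),y\rangle.\end{aligned}\tag{7}$$
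Indeed, move all factors but the rightmost one over to $y$. The resulting vector avoids $i$, so we may insert $Q_i$, use (6), and proceed by induction.

Since $\pi(E_{ij})^*=\pi(E_{ji})$ on $\mathcal D$, the case $R=1$ shows that $b_r$ is self-adjoint. Applying it to two slots in both orders shows that the $b_r$ commute. The group $\mathfrak S_k\times\mathfrak S_l$ permutes them. Thus $\mathcal H_{k,l}$ is a $*$-module over
$$\mathcal A_{k,l}=\mathbf C[b_1,\dots,b_{k+l}]\rtimes(\mathfrak S_k\times\mathfrak S_l).$$

We need two more rules. Differentiating (2) gives
$$\langle\pi(E_{n_1n_2}E_{n_2n_3}\cdots E_{n_Rn_1})\xi(v),y\rangle=\kappa_R\langle\xi(v),y\rangle\tag{8}$$
if $y$ avoids $n_1,\dots,n_R$. The numbers $\kappa_R$ depend only on $\chi$.

Call $(k,l)$ a *lowest type* if $\mathcal H_{k,l}\ne0$ and $\mathcal H_{k-1,l-1}=0$; the latter holds by convention if $kl=0$. Let $(k,l)$ be such a type, and let $v$ contain $e_i$ and $\bar e_j$. If $y$ avoids $i,j,n_1,\dots,n_{R-1}$, then
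$$\langle\pi(E_{jn_{R-1}}\cdots E_{n_1i})\xi(v),y\rangle=0.\tag{9}$$
Indeed, after inserting the corresponding projections, the left vector comes from $\mathcal H_{k-1,l-1}$ by Proposition 3.

**Proposition 4.** *Let $(k,l)$ be a lowest type and $\mathcal W\subset\mathcal H_{k,l}$ a closed submodule. Let $T_{\mathcal W}$ be the subrepresentation generated by the vectors $\xi(v)$, $\xi\in\mathcal W$. Then $T_{\mathcal W}$ is determined up to equivalence by $\chi$ and the $\mathcal A_{k,l}$-module $\mathcal W$. Its space of intertwiners of type $(k,l)$ is $\mathcal W$. It is irreducible if and only if $\mathcal W$ is.*

*Proof.* We claim that for $Y\in\mathcal U$ and monomials $v,w$ there is an element $a\in\mathcal A_{k,l}$, depending only on $\chi,Y,v,w$, such that
$$\langle\pi(Y)\xi(v),\eta(w)\rangle=\langle a\xi,\eta\rangle\qquad\text{for all }\xi,\eta\in\mathcal H_{k,l}.\tag{10}$$
We use induction on the degree of $Y$. For $Y=Y_1\cdots Y_D$ with $Y_i\in gl_\infty$, the left side is a $U$-invariant multilinear function of $Y_1,\dots,Y_D,v,\bar w$. By the first fundamental theorem of invariant theory it is a linear combination of complete contractions. The coefficient of a contraction is the value of the function on basis vectors such that contracted pairs carry equal indices, and different pairs carry different indices. So we may assume that $Y$ is a product of matrix units and that each index occurs in $Y\otimes v\otimes\bar w$ exactly twice, once on $e$ and once on $\bar e$.

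If an index $i$ occurs twice in $v$ or twice in $w$, inserting $Q_i$ shows that the left side vanishes. Otherwise $v,w$ are standard. The factors of $Y$ then split into cycles and chains with disjoint sets of indices, and each chain joins two slots. By induction we may reorder the factors at will.

If some chain joins two slots of $v$, we put it on the right and obtain zero by (9). If none does, then by counting slots no chain joins two slots of $w$. In that case (7) and (8), applied in succession, leave a polynomial in the $b_r$ times a permutation. This proves (10).

By Proposition 2, the function $\langle\pi(u)\xi(v),\eta(w)\rangle$ is analytic on the connected group $U(N)$, so it is determined by (10). By (1) the same is true of the matrix elements of $T(G)$ between these vectors. This proves the first assertion. It also shows that orthogonal submodules generate orthogonal subrepresentations, which gives the second assertion and the "only if" part. Finally, an operator commuting with $T_{\mathcal W}$ acts on $\mathcal W$ and commutes there with $\mathcal A_{k,l}$. If $\mathcal W$ is irreducible, the operator is scalar on the generating vectors, hence scalar. $\square$

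In an irreducible $*$-module over $\mathcal A_{k,l}$ the symmetric polynomials in the $b_r$ are scalars, so the joint spectrum is finite. The module is therefore induced from a joint eigenspace, on which the stabilizer acts irreducibly. It is labeled by diagrams $\lambda(x),\mu(x)$, $x\in\mathbf R$. These are the symmetry types of the slots of type $V$ and of type $\bar V$ carrying the eigenvalue $x$; one row means symmetric.

**Proposition 5.** *If $(k,l)$ is a lowest type and $\mathcal H_{k,l}$ contains the module with labels $\lambda,\mu$, then*
$$\begin{aligned}\lambda_1(x)+\mu_1(x)&\le m(x)&&\text{for }0<x<1,\\ \ell(\lambda(x))+\ell(\mu(x))&\le m(x)&&\text{for }x\notin[0,1].\end{aligned}\tag{11}$$

*Proof.* We first compute $\kappa_R$ for $R\ge2$. Let
$$u=(1+t_1E_{12})\cdots(1+t_{R-1}E_{R-1,R}),\qquad g=u(1+t_RE_{R1}),\qquad t=t_1\cdots t_R.$$
Then $\kappa_R$ is the coefficient of $t$ in $\det F(g)$. We have $\det g=1$ and $u^{-1}=1-\sum_{i<R} t_iE_{i,i+1}$. Therefore
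$$\det(1+x(g-1))=1+xt_R\big[(x+(1-x)u^{-1})^{-1}\big]_{1R}=1+t\,x(1-x)^{R-1}.$$
Differentiating at $x=0$ and $x=1$ gives $\mathrm{tr}(g-1)=t$ and $\mathrm{tr}(g^{-1}-1)=t\,\delta_{R,2}$. By (4),
$$\kappa_R=\int(1-x)^{R-2}\,d\nu(x),\qquad\nu=\gamma^+\delta_0+\gamma^-\delta_1+\sum_{x\ne0,1}m(x)|x(1-x)|\,\delta_x.\tag{12}$$

Let $\xi\in\mathcal H_{k,l}$ be a unit vector, $v$ a standard monomial, and $a,z$ two new indices. By Proposition 3 there is $\zeta\in\mathcal H_{k+1,l+1}$ with
$$\zeta(v\otimes e_a\otimes\bar e_z)=\pi(E_{az})\xi(v).$$
Write $b_a,b_z$ for the operators of the two added slots. By (7), the map $\xi\mapsto\zeta$ commutes with the operators $b_r$ of the old slots. Moreover,
$$b_a\zeta=b_z\zeta,\qquad\langle(1-b_a)^R\zeta,\zeta\rangle=\kappa_{R+2}.\tag{13}$$
For the first equality, apply $E_{an}E_{nz}=E_{nz}E_{an}+E_{az}$ to $\xi(v)$ and then apply $Q_n$. By (6) this gives $(1-b_a)\zeta=-b_z\zeta+\zeta$. For the second, (7) expresses the left side as the matrix element of a cycle of length $R+2$, and (8) applies.

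Since $\nu$ has compact support, (12) and (13) show that it is the spectral measure of $b_a$ in $\zeta$. Let $\zeta_x$ be the projection of $\zeta$ on $\ker(b_a-x)$. By (13) it is also the projection on $\ker(b_z-x)$.

Let $\sigma_r$ interchange an old slot $r$ with the added slot of the same type. Let $r$ be of type $V$ and $r'$ of type $\bar V$. We claim that
$$\begin{gathered}\|\zeta_x\|^2=\nu(\{x\}),\qquad\langle\zeta_x,\sigma_r\zeta_x\rangle=\langle\zeta_x,\sigma_{r'}\zeta_x\rangle=x(x-1),\\ \langle\zeta_x,\sigma_r\sigma_{r'}\zeta_x\rangle=0,\end{gathered}\tag{14}$$
provided that the old slots involved carry the eigenvalue $x$ on $\xi$.

A transposition turns the spectral projection of an added slot into that of an old slot, and the latter fixes $\zeta$. So in the last three products $\zeta_x$ may be replaced by $\zeta$. Let the slots $r,r'$ of $v$ carry $e_i,\bar e_j$. The three products are then matrix elements, between $\xi(v)$ and $\xi(v')$, of
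$$E_{zi}E_{az}=E_{az}E_{zi}-E_{ai},\qquad E_{ja}E_{az}=E_{az}E_{ja}+E_{jz},\qquad E_{az}E_{ji}.$$
Here $v'$ has $a$ in place of $i$, or $z$ in place of $j$, or both. By (7) and (9) their values are $(1-x)^2-(1-x)$, $\;x^2-x$ and $0$. This proves (14).

For $0<x<1$ put $p=\lambda_1(x)$, $p'=\mu_1(x)$, $s=1$. For $x\notin[0,1]$ put $p=\ell(\lambda(x))$, $p'=\ell(\mu(x))$, $s=-1$. We can choose $\xi$ with eigenvalue $x$ on $p$ slots $r$ and on $p'$ slots $r'$, symmetric in each of these two sets if $s=1$ and antisymmetric if $s=-1$. The vector $\zeta_x$ has the same symmetry. Symmetrization, or antisymmetrization, over the sets enlarged by the added slots is an orthogonal projection. Hence
$$0\le\Big\langle\zeta_x,\big(1+s\sum_r\sigma_r\big)\big(1+s\sum_{r'}\sigma_{r'}\big)\zeta_x\Big\rangle=\big(m(x)-p-p'\big)\,|x(1-x)|.\tag{15}$$
This is (11). $\square$

**Proposition 6.** *Let $F$ be as in (4), and let $\lambda,\mu$ be almost everywhere empty and satisfy (11). Put $k=\sum|\lambda(x)|$, $l=\sum|\mu(x)|$. There is an admissible representation with asymptotic character $\det F$, all of whose types $(k',l')$ have $k'\ge k$, $l'\ge l$, and such that $\mathcal H_{k,l}$ contains the module with labels $\lambda,\mu$.*

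*Proof.* Let $x\le\frac12$, $x\neq0$, and $m=m(x)$. Take the Fock space over $(V\otimes\mathbf C^m)\oplus(\bar V\otimes\bar{\mathbf C}^m)$, fermionic for $x>0$ and bosonic for $x<0$. Denote the annihilation operators of the two summands by $A_{it},B_{it}$, $1\le t\le m$. Let $\tau$ be the natural action, and put
$$C_{it}=\sqrt{1-x}\,A_{it}+\sqrt{|x|}\,B_{it}^*,\qquad\pi(E_{ij})=\sum_tC_{it}^*C_{jt}.\tag{16}$$
This is a Bogoliubov transformation in each mode. So $\pi$ integrates to $U$, and (1) holds. The vacuum expectation of $z^{C^*C}$ in one mode is $F_x(z)$. Since the Fock space factorizes over the indices $i$, the asymptotic character is $\det F_x^m$. Substituting (16) in (6) gives $b_r=x$ for every slot.

The natural action of $U(m)$ commutes with $G$. Let $(\alpha,\beta)$ be $(\lambda(x)^t,\mu(x)^t)$ for fermions and $(\lambda(x),\mu(x))$ for bosons. By (11) there is an irreducible $U(m)$-module with highest weight $(\alpha_1,\alpha_2,\dots,-\beta_2,-\beta_1)$. Let $T_x$ be its isotypic component. This module occurs in $(\mathbf C^m)^{\otimes k'}\otimes(\bar{\mathbf C}^m)^{\otimes l'}$ only if $k'\ge|\alpha|$ and $l'\ge|\beta|$. It does occur in $S_\alpha(\mathbf C^m)\otimes S_\beta(\bar{\mathbf C}^m)$. By the Cauchy formulas, $T_x$ therefore contains $S_{\lambda(x)}(V)\otimes S_{\mu(x)}(\bar V)$ in its lowest degree.

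For $x=0$ let $T_0$ be $S_{\lambda(0)}(V)$ for the first factor of $G$, tensored with $S_{\mu(0)}(\bar V)$ for the second. Here $\chi=1$ and $b_r=0$. For $x>\frac12$ compose the construction for $1-x$ with complex conjugation on $G$. This interchanges $V$ and $\bar V$, and replaces $b_r$ by $1-b_r$ and $F(z)$ by $F(z^{-1})$.

Let $S$ be the finite set where $\lambda$ or $\mu$ is nonempty. Let $F'$ be $F$ with the factors indexed by $S$ removed. The function $\det F'(ug^{-1})$ is positive definite on $G$. Let $T'$ be its GNS representation. Its cyclic vector $\Omega$ is $\tau$-invariant, so $T'$ is admissible. The weak limit of $\pi(u^{(n)})$, computed on the translates of $\Omega$, is $\det F'(u)$. As in Proposition 1, this gives (2).

Now take $T'\otimes\bigotimes_{x\in S}T_x$. Asymptotic characters multiply and degrees add. On a product of $\Omega$ with lowest vectors of the $T_x$, the operator $b_r$ acts as in the factor containing the slot $r$. Indeed, the other terms of the Leibniz rule in (6) still contain the index $i$ and are annihilated by $Q_i$. These products generate the required module. $\square$

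**Theorem 1.** *The irreducible admissible representations of $U(\infty)\times U(\infty)$, up to equivalence, are in one-to-one correspondence with the triples $(F,\lambda,\mu)$, where $F$ has the form (4), and $\lambda,\mu$ are families of Young diagrams on $\mathbf R$, almost all empty, satisfying (11). Each of them is contained in the tensor product constructed in Proposition 6.*

*Proof.* Let $T$ be irreducible. Proposition 1 provides $F$. The operators $\tau(z\cdot1_N)$ converge strongly to the operator equal to $z^{k-l}$ on the type $(k,l)$, and the limit commutes with $T(G)$. So $k-l$ is constant, and there is a unique occurring type with $k+l$ minimal. By Proposition 4, $\mathcal H_{k,l}$ is irreducible, and together with $F$ it determines $T$. Its labels satisfy (11) by Proposition 5. Conversely, Propositions 6 and 4 give an irreducible representation with any prescribed triple. $\square$

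## 3. REPRESENTATIONS OF THE ALGEBRA $A_\infty$

Split the space with basis indexed by $\mathbf Z$ into $V^+$ (indices $>0$) and $V^-$ (indices $\le0$). Identify $V^+\oplus V^-$ with $V\otimes\mathbf C^2$, so that $e_i^+$ has the index $i$ and $e_i^-$ the index $1-i$. The sign is called the *colour*. The matrix unit taking $e_j^{s'}$ to $e_i^s$ is denoted by $E_{ij}^{ss'}$. Let $\mathbf G=U(2\infty)$ be the finitary unitary group of this space, and let $\mathbf K=U\times U$ be its block diagonal subgroup.

**Definition 3.** *A representation $\mathbf T$ of $\mathbf G$ is admissible of level $c\in\mathbf Z$ if both factors of $\mathbf K$ act tamely in*
$$\theta(g^+,g^-)=\det(g^-)^{-c}\,\mathbf T(g^+\oplus g^-).\tag{17}$$

The twist in (17) is the usual shift of the generators $h_i$, $i\le0$, by the central charge. Thus Definition 3 says that the vectors annihilated by almost all $e_i,f_i,h_i$ are dense. Such a vector is annihilated by almost all generators on each diagonal, so that the infinite sums in $A_\infty$ become finite on it.

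Let $P$ be the projection of $\mathbf C^2$ on the vector $(1,1)$. Define
$$T(u,g)=\det(g)^{-c}\,\mathbf T\big(u\otimes P+g\otimes(1-P)\big).\tag{18}$$
This is an admissible representation of $G$, with $\tau(g)=\theta(g,g)$. We use for it the notation of Section 2.

Applying the Kirillov–Olshanski theorem to both factors of $\mathbf K$, we see that $\theta$ is a sum of submodules of tensor products of $V^\pm$ and $\bar V^\pm$. So every slot has a colour. Let $s_i\in\mathbf K$ change the sign of $e_i^-$. If the slot $r$ of a standard monomial $v$ carries the index $i$, define $\varepsilon_r$ by $\theta(s_i)\xi(v)=(\varepsilon_r\xi)(v)$. The $\varepsilon_r$ are commuting self-adjoint involutions. If $\xi$ is a joint eigenvector, then
$$\theta(g^+,g^-)\,\xi(v)=\xi(\tilde v),\tag{19}$$
where $\tilde v$ is obtained by applying $g^\pm$ in the slots with $\varepsilon_r=\pm1$.

**Proposition 7.** *If $\mathbf T$ is irreducible, then $T$ has an asymptotic character. Whenever $T$ has an asymptotic character $\det F$,*
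$$F(z)=z^cF(z^{-1}),\qquad\varepsilon_rb_r\varepsilon_r=1-b_r,\qquad\varepsilon_rb_{r'}=b_{r'}\varepsilon_r\quad(r\ne r').\tag{20}$$

*Proof.* The weak limit in Proposition 1 commutes with all of $\mathbf T(\mathbf G)$, so it is a scalar.

Let $d$ multiply $e_i$ by $z$ and fix the other basis vectors. Conjugation by $s_i$ interchanges $P$ and $1-P$ at the index $i$. It takes $\pi(d)$ to $z^c\pi(d^{-1})\tau(d)$. The expectation in a vector avoiding $i$ gives the first relation.

Conjugation by $s_is_n$ takes $\pi(E_{ni})$ to $\tau(E_{ni})-\pi(E_{ni})$, and likewise for $E_{in}$. Together with (6) this gives the second relation. The third holds because $s_j$ commutes with $E_{ni}\otimes P$ for $j\ne n,i$. $\square$

By uniqueness of the parameters in (4), the first relation in (20) means that
$$m(x)=m(1-x),\qquad\gamma^+=\gamma^-=\gamma,\qquad 2n+m(\tfrac12)=c.$$
Introducing the integers $m(\pm)=\frac12\big(m(\frac12)\pm c\big)$, we obtain
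$$F(z)=\Big(\frac{1+z}2\Big)^{m(+)}\Big(\frac{1+z^{-1}}2\Big)^{m(-)}e^{\gamma(z+z^{-1}-2)}\prod_{x<1/2,\;x\neq0}\big(F_x(z)F_x(z^{-1})\big)^{m(x)}.\tag{21}$$

Let $\mathcal B_{k,l}$ be the algebra obtained by adjoining the $\varepsilon_r$ to $\mathcal A_{k,l}$. For one slot, the irreducible $*$-representations of the pair $(b,\varepsilon)$ are of two kinds. There are two-dimensional ones, in which $b$ has the spectrum $\{x,1-x\}$ with $x<\frac12$. There are also two one-dimensional ones, with $b=\frac12$. To the latter we give the label $\varepsilon$ for a slot of type $V$, and the label $-\varepsilon$ for a slot of type $\bar V$.

As before, the irreducible $*$-modules over $\mathcal B_{k,l}$ are labeled by diagrams $\lambda(x),\mu(x)$, now with $x\in X$. For $x<\frac12$ these diagrams are read off from a joint eigenspace in which all slots with the label $x$ have $b_r=x$.

**Proposition 8.** *Proposition 4 holds for $\mathbf T$, with $\mathcal B_{k,l}$ in place of $\mathcal A_{k,l}$ and $(\chi,c)$ in place of $\chi$.*

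*Proof.* We have
$$e^{2i\varphi}P+(1-P)=e^{i\varphi}\begin{pmatrix}\cos\varphi&i\sin\varphi\\ i\sin\varphi&\cos\varphi\end{pmatrix}.$$
By the Cartan decomposition of $U(2N)$, every element of $\mathbf G$ therefore has the form
$$g_1\big(u\otimes P+1\otimes(1-P)\big)g_2,\qquad g_1,g_2\in\mathbf K.$$
By (17) and (19), the matrix elements of $\mathbf T$ between the vectors $\xi(v)$ are linear combinations of those of $\pi$, taken between the colour components of the intertwiners. The coefficients depend only on $c,g_1,g_2$ and the monomials. The rest of the proof of Proposition 4 applies without change. $\square$

**Proposition 9.** *Let $T$ have an asymptotic character, and let $(k,l)$ be a lowest type. Then $m(\pm)\ge0$, and the labels of any irreducible $\mathcal B_{k,l}$-submodule of $\mathcal H_{k,l}$ satisfy condition (b).*

*Proof.* For $x<\frac12$ this is Proposition 5. For the labels $\pm$ we refine its proof, keeping its notation.

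The vector $y=\xi(v)$ is differentiable along $\mathbf K$. By (19) and Proposition 2 it is also differentiable along all $\mathbf K$-conjugates of the first factor of $G$. These directions span the Lie algebra of $\mathbf G$. Since $y$ avoids $a$ and $z$,
$$\pi(E_{az})y=\tfrac12\mathbf T(E^{+-}_{az})y+\tfrac12\mathbf T(E^{-+}_{az})y.$$
The two terms have $(\varepsilon_a,\varepsilon_z)=(1,-1)$ and $(-1,1)$. Transposing $a$ and $z$ shows that $\|\mathbf T(E^{-+}_{az})y\|=\|\mathbf T(E^{-+}_{za})y\|$. The commutation relation, applied in each isotypic component of the corresponding $SU(2)$, gives
$$\|\mathbf T(E^{+-}_{az})y\|^2-\|\mathbf T(E^{-+}_{za})y\|^2=\langle\mathbf T(E^{--}_{zz}-E^{++}_{aa})y,y\rangle=c.$$
Hence
$$\varepsilon_a\zeta=-\varepsilon_z\zeta,\qquad\langle\varepsilon_a\zeta,\zeta\rangle=c/4.\tag{22}$$

By (13) and (20), $\zeta$ lies in $\ker(b_a-b_z)$, while $\varepsilon_a\zeta$ lies in $\ker(b_a+b_z-1)$. The projections on these kernels commute, and their product is the projection on $b_a=b_z=\frac12$. So (22) also holds with $\zeta_{1/2}$ in place of $\zeta$. Put
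$$\zeta^\pm=\tfrac12(1\pm\varepsilon_a)\zeta_{1/2}=\tfrac12(1\mp\varepsilon_z)\zeta_{1/2}.$$
Since $\|\zeta_{1/2}\|^2=m(\frac12)/4$, we get $\|\zeta^\pm\|^2=m(\pm)/4$. In particular $m(\pm)\ge0$.

Choose $\xi$ symmetric in $p=\lambda_1(+)$ slots of type $V$ and in $p'=\mu_1(+)$ slots of type $\bar V$, all with the label $+$. A transposition turns the colour projection of an added slot into that of an old slot, which fixes $\zeta_{1/2}$. So the last three products in (14) are the same for $\zeta^+$ as for $\zeta_{1/2}$. The inequality (15), written for $\zeta^+$, becomes
$$0\le\big(m(+)-p-p'\big)/4.$$
The label $-$ is treated in the same way. $\square$

**Proposition 10.** *For any data satisfying (a) and (b) there is an admissible representation of level $c$, with the function (21), whose smallest type contains the $\mathcal B_{k,l}$-module with labels $\lambda,\mu$.*

*Proof.* We extend the models of Proposition 6 to $\mathbf G$.

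For the label $+$ take the fermionic Fock space with $m=m(+)$, and put
$$\mathbf T(E_{ij}^{ss'})=\sum_tC^{s*}_{it}C^{s'}_{jt},\qquad C^+=A,\quad C^-=B^*.\tag{23}$$
This representation is admissible of level $m$. Its restriction (18) is the model (16) with $x=\frac12$. The slots of type $V$ have the colour $+$, and those of type $\bar V$ the colour $-$. For the label $-$ compose (23), taken with $m=m(-)$, with complex conjugation.

For $x<\frac12$, $x\ne0$, take two colours of modes $A^s_{it},B^s_{it}$, with $m=m(x)$ and the same statistics as in (16). Put
$$\begin{gathered}C^s=\sqrt{1-x}\,A^s+s\sqrt{|x|}\,B^{s*},\qquad D^s=\sqrt{1-x}\,B^s-s\,\mathrm{sgn}(x)\sqrt{|x|}\,A^{s*},\\ \mathbf T(E^{ss'}_{ij})=\sum_t\big(C^{s*}_{it}C^{s'}_{jt}-D^{s'*}_{jt}D^s_{it}\big).\end{gathered}\tag{24}$$
The operators $C^s,D^s$ are canonical, so (24) defines a representation of $\mathbf G$. For $s=s'$ the sum equals $\sum_t(A^{s*}_{it}A^s_{jt}-B^{s*}_{jt}B^s_{it})$. Hence the representation is admissible of level zero.

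The operators $\pi(E_{ij})$ involve only $C^++C^-$ and $D^++D^-$. The first of these is built from $A^++A^-$ and $B^+-B^-$, the second from $B^++B^-$ and $A^+-A^-$. So the restriction to $G$ is the model (16) tensored with its conjugate. Its function is $(F_x(z)F_x(z^{-1}))^m$, and the joint eigenspace where all $b_r=x$ is that of the model (16).

In each of these models pass to the isotypic component of $U(m)$ chosen in Proposition 6. Its lowest type then contains the module with the diagrams $\lambda(x),\mu(x)$ at the given label. For $x=0$ take $S_{\lambda(0)}(V^+\oplus V^-)\otimes S_{\mu(0)}(\bar V^+\oplus\bar V^-)$.

It remains to supply the factor $F'$ of (21) which contains $\gamma$ and those $x<\frac12$ where both diagrams are empty. It is a uniform limit of finite products of functions $F_x(z)F_x(z^{-1})$; the exponential is obtained with $x=\gamma/n$ and $m=n\to\infty$. By the Cartan decomposition, the corresponding products of vacuum expectations of (24) converge uniformly on each $U(2N)$. The limit is positive definite, $\mathbf K$-biinvariant, and multiplicative on elements moving disjoint sets of indices. As in Proposition 6, its GNS representation is admissible of level zero and has the asymptotic character $\det F'$.

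The tensor product of all these representations has the required properties, by the last paragraph of the proof of Proposition 6. $\square$

**Theorem 2.** *The irreducible admissible unitary representations of $A_\infty$ of level $c$, up to equivalence, are in one-to-one correspondence with the data $(\gamma,m,\lambda,\mu)$, $\gamma\ge0$, satisfying (a) and (b). Each of them is contained in the tensor product constructed in Proposition 10.*

*Proof.* Let $\mathbf T$ be irreducible. Proposition 7 gives the function (21). As in Theorem 1, $k-l$ is constant, so the smallest type is unique. By Proposition 8 its $\mathcal B_{k,l}$-module is irreducible, and together with (21) it determines $\mathbf T$. All these data are invariants of $\mathbf T$, and they satisfy (a) and (b) by Proposition 9. Conversely, Propositions 10 and 8 realize any such data. $\square$

**Corollary 1.** *The finite signature representations of $A_\infty$ are those with $\gamma=0$, and with $m,\lambda,\mu$ supported at the label $+$. Every irreducible admissible representation is contained in the tensor product of a finite signature representation, the conjugate of another one, and a representation of level zero.*

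*Proof.* In (23) the operators $\mathbf T(E^{-+}_{ij})$ lower the type, so they annihilate the lowest type of an isotypic component. This type therefore generates a highest weight module. With $m=m(+)$, $\lambda=\lambda(+)$ and $\mu=\mu(+)$, its signature is
$$(\dots,m,\ \dots,\ m-\mu_2,\ m-\mu_1;\ \lambda_1,\ \lambda_2,\ \dots,\ 0,\dots).\tag{25}$$
Condition (b) says exactly that (25) is nonincreasing. Up to a common shift, which does not change the representation of $A_\infty$, every finite signature arises in this way. The second assertion follows from Theorem 2 and the construction in Proposition 10. $\square$

We note finally that condition (b) is an exclusion principle. For each label $x\ne0$ it bounds the excitations by the order $m(x)$ of a Fermi or Bose parastatistics, and admissibility forces all these orders to be integers. We have not treated the case $h\neq0$, nor Olshanski's conjecture for the remaining classical pairs.
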